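\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\ep}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cW}{\mathcal W}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\sP}{\mathsf P}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\sK}{\mathsf K}
\newcommand{\sA}{\mathsf A}
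\newcommand{\sE}{\mathsf E}
\newcommand{\sF}{\mathsf F}
\newcommand{\sS}{\mathsf S}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fT}{\mathfrak T}
\newcommand{\fh}{\mathfrak h}

\title[The sharp acoustic threshold for a capillary liquid]{The sharp acoustic threshold in the incompressible limit of the free-boundary 3-D Euler equations with surface tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how much sound an inviscid liquid drop can carry in the incompressible limit. Let $\ep$ be the Mach number and let $\delta$ be the amplitude of the acoustic part of smooth initial data. Earlier results on this limit require $\delta\lesssim\ep$, while ill-prepared data have $\delta\sim1$. For fixed positive surface tension we prove that the threshold is $\delta\sim\ep^{2/3}|\log\ep|$. Up to this size, solutions with arbitrary vorticity exist on every compact interval on which the incompressible flow is smooth, and converge to it with all space derivatives. Above this size, uniform estimates are false: there are data converging in $C^\infty$ to a ball at rest whose velocity becomes unbounded in every $H^s$, $s>5/2$, in a time tending to zero. The cause is parametric resonance between sound and capillary waves. The convergence theorem also allows the surface tension $\sigma$ to vanish with $\ep$, provided $\ep\le\delta\lesssim(\sigma\ep^2)^{1/3}|\log\ep|$. In that case the Taylor sign condition is required of the incompressible flow only.
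\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction}

\subsection{A slightly compressible liquid in Eulerian variables}
An isentropic inviscid liquid filling a bounded domain $\Omega(t)\subset\mathbb R^3$ with free boundary $\Gamma(t)$ obeys
\begin{subequations}\label{euler}
\begin{alignat}{2}
\p_tu+u\cdot\nabla u+\nabla h&=0&\quad&\text{in }\Omega(t),\\
\p_t\rho+\Div(\rho u)&=0&&\text{in }\Omega(t),\\
p=\sigma H,\qquad \mathcal V(\Gamma(t))&=u\cdot n&&\text{on }\Gamma(t).
\end{alignat}
\end{subequations}
Here $u,\rho,p,h$ are the velocity, density, pressure and enthalpy, $n$ is the outer unit normal, $\mathcal V$ is the normal velocity, $H$ is the sum of the principal curvatures, and $\sigma\in(0,1]$ is the surface tension. The Mach number $\ep$ enters through the equation of state
\begin{equation}\label{eos}
\rho=\varrho(\ep^2h),\qquad p=\ep^{-2}P(\ep^2h),\qquad P'=\varrho,\quad P(0)=0,
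\end{equation}
where $\varrho$ is a fixed function, smooth near $0$, with $\varrho(0)=\varrho'(0)=1$. This includes the Courant--Friedrichs law $p=(\rho^\gamma-1)/(\gamma\ep^2)$. The Laplace--Young condition becomes
\[
h=\beta(H),\qquad \beta(H):=\ep^{-2}P^{-1}(\ep^2\sigma H)=\sigma H+O(\ep^2).
\]

The \emph{acoustic amplitude} $\delta$ of the initial data is the size of $\Div u_0$ and $(\rho_0-1)/\ep$. Data with $\delta\lesssim\ep$ are called well-prepared, and data with $\delta\sim1$ ill-prepared. Sound of amplitude $\delta$ produces accelerations of size $\delta/\ep$. As soon as $\delta\gg\ep$, the Taylor coefficient $-\p_nh$ can therefore be large and change sign on the time scale $\ep$. We ask for which $\delta$ the solutions of \eqref{euler} remain under control as $\ep\to0$.

\subsection{Prior results}

\subsubsection{Fixed Mach number}
Local existence for a compressible liquid with $\sigma=0$ is due to Lindblad \cite{Lin05} and Trakhinin \cite{Tr09}. Coutand, Hole and Shkoller \cite{CHS} proved well-posedness for $\sigma>0$ with no sign condition on the pressure. They also justified the limit $\sigma\to0$ under the Taylor sign condition. A Hadamard theory for $\sigma=0$ was recently given by T.~Luo and R.~Zhang \cite{LZh26}. For the incompressible problem with surface tension see \cite{CS07,SZ08}.

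\subsubsection{The incompressible limit}
Without a free boundary, Sobolev estimates for the Euler equations are uniform in $\ep$ even for ill-prepared data; see \cite{KM81,Sch86,Uk86,MS01}. For a liquid with a free boundary, the limit was established by Lindblad and Luo \cite{LL18} and Luo \cite{Luo18} when $\sigma=0$, and by Disconzi and Luo \cite{DL20} when $\sigma>0$. J.~Zhang \cite{Z21,Z24} and C.~Luo and J.~Zhang \cite{LZ} removed the assumption that high-order time derivatives are initially bounded, and \cite{LZ} treats $\ep\to0$ and $\sigma\to0$ simultaneously. All of these results need at least a bounded initial acceleration, so that $\delta\lesssim\ep$. The ill-prepared case is raised as a further goal in \cite[Section 2.2]{LZ}. For a viscous fluid without surface tension, Masmoudi, Rousset and Sun \cite{MRS} reach $\delta\sim\ep^{1/2}$, and point to the Taylor sign condition as an obstacle to general data. We know of no earlier Sobolev result for \eqref{euler} with $\delta\gg\ep$, positive or negative.

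\subsubsection{Parametric resonance}
A periodically accelerated liquid surface develops Faraday waves. Their linear theory is due to Benjamin and Ursell \cite{BU54}, and a nonlinear stability regime for the viscous problem was found in \cite{ATWY}. In the capillary regime the wavelength is proportional to the power $-2/3$ of the driving frequency, a law used in ultrasonic atomization \cite{La62}. A Mathieu-type equation coupling the breathing and shape modes of a foam drop was derived formally in \cite{AMH}. We show that this mechanism, driven by the liquid's own sound, decides the incompressible limit.

\subsection{Lagrangian variables}
Fix a smooth, bounded, connected domain $\Omega\subset\mathbb R^3$ with boundary $\Gamma$ and outer unit normal $N$. Let $\eta(t,\cdot):\Omega\to\Omega(t)$ be the flow map and $J=\det\nabla\eta>0$. The function $\mu=\rho J$ is independent of time. Thus $\rho=\mu/J$ and $h=h(\eta):=\ep^{-2}\varrho^{-1}(\mu/J)$, and \eqref{euler} is equivalent to $F(\eta)=0$, where $F=(F_1,F_2)$ and
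\begin{equation}\label{F}
F_1(\eta)=\nabla\eta^{T}\eta_{tt}+\nabla h(\eta)\ \text{ in }\Omega,\qquad
F_2(\eta)=h(\eta)-\beta(H(\eta))\ \text{ on }\Gamma .
\end{equation}
Smooth initial data $(\eta_0,v_0,\rho_0)$ for $(\eta,\eta_t,\rho)$ determine $\mu$ and, through $F_1=0$, a formal Taylor series for $\eta$ at $t=0$. The data are \emph{compatible} if this series satisfies $F_2=0$. Compatibility is necessary for a smooth solution to exist.

\subsection{The reference flow and the initial data}
The parameter $\ep$ ranges over a subset of $(0,1/2)$ accumulating at $0$. The numbers $\sigma,\delta$ and all functions may depend on $\ep$. For a family of smooth functions, $f=O(\alpha)$ means that $\limsup_{\ep\to0}\alpha^{-1}\norm{f}_{C^j(\overline\Omega)}<\infty$ for each $j$, uniformly in $t$ if $f$ depends on time.

\begin{defn}\label{def.ref}
A \emph{reference flow} on a fixed interval $[0,T]$ is a family $(\bar\eta,\bar p)$, bounded in $C^\infty([0,T]\times\overline\Omega)$, of solutions of the incompressible problem
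\[
\nabla\bar\eta^T\bar\eta_{tt}+\nabla\bar p=0,\quad \bar J_t=0\quad\text{in }\Omega,\qquad \bar p=\sigma H(\bar\eta)\quad\text{on }\Gamma,
\]
such that, for some $c>0$ independent of $\ep$, we have $|\bar\eta(t,y)-\bar\eta(t,y')|\ge c|y-y'|$ and
\begin{equation}\label{taylor}
\text{either}\quad\sigma\ge c\qquad\text{or}\quad \bar n\cdot\bar\eta_{tt}\ge c\ \text{ on }[0,T]\times\Gamma .
\end{equation}
\end{defn}

The second alternative is the Taylor sign condition. If $\sigma$ is fixed, any smooth incompressible solution is a reference flow on each compact interval $[0,T]$ of its lifespan.

\begin{defn}\label{def.data}
Compatible data have \emph{amplitude $\delta$} relative to $\bar\eta$ if there is $\phi_0=O(\delta)$ with $\phi_0|_\Gamma=0$ such that
\begin{equation}\label{data}
\begin{gathered}
\eta_0=\bar\eta(0)+O(\ep\delta),\qquad \rho_0=1+O(\ep\delta),\\
v_0=\bar\eta_t(0)+\nabla\bar\eta(0)^{-T}\nabla\phi_0+O(\ep\delta).
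\end{gathered}
\end{equation}
\end{defn}

The form of $v_0$ is no restriction. A velocity whose divergence is $O(\delta)$ is the sum of a solenoidal field and the gradient of an $O(\delta)$ function vanishing on the boundary. One takes the solenoidal field as the incompressible datum.

\subsection{Main results}

\begin{thm}[Convergence up to the threshold]\label{thm1}
Let $\bar\eta$ be a reference flow on $[0,T]$, and suppose that for some constant $C$
\begin{equation}\label{threshold}
\ep\le\delta\le C(\sigma\ep^2)^{1/3}|\log\ep| .
\end{equation}
For any data of amplitude $\delta$ and all small $\ep$, the system \eqref{euler} has a unique smooth solution on $[0,T]$. On this interval,
\begin{equation}\label{conv}
\eta-\bar\eta=O(\ep^{1/2}\delta),\qquad \eta_t-\bar\eta_t=O(\delta),\qquad\rho-1=O(\ep\delta).
\end{equation}
\end{thm}

\begin{thm}[Norm inflation above the threshold]\label{thm2}
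Fix $\sigma$, let $\Omega$ be the unit ball, and suppose that $\delta/(\ep^{2/3}|\log\ep|)\to\infty$. There are radii $r_\ep\to1$, times $t_\ep\to0$, and data of amplitude $\delta$ relative to the ball at rest $\bar\eta=r_\ep y$, such that
\begin{enumerate}
\item $(\eta_0-y,\ v_0,\ (\rho_0-1)/\ep)\to0$ in $C^\infty(\overline\Omega)$;
\item the solution of \eqref{euler} is smooth on $[0,t_\ep]$;
\item $\norm{u(t_\ep)}_{H^s(\Omega(t_\ep))}\to\infty$ for every $s>5/2$.
\end{enumerate}
\end{thm}

Thus, for fixed $\sigma$, uniform Sobolev bounds hold for all data of amplitude $\delta$ if and only if $\delta\lesssim\ep^{2/3}|\log\ep|$. In particular, for ill-prepared data there is no uniform $H^s$ estimate with $s>5/2$, whatever loss of derivatives is allowed.

\begin{rem}
Condition \eqref{threshold} permits $\sigma\to0$ and $\delta/\ep\to\infty$ together, for instance $\sigma=\ep^{1/2}$ and $\delta=\ep^{5/6}$. The Taylor coefficient of the compressible data may then tend to $-\infty$ (Remark~\ref{rem.data}). The estimates uniform in $\sigma$ in \cite{CHS,LZ} require this coefficient to be positive.
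\end{rem}

\begin{rem}
Theorem~\ref{thm1} concerns families bounded in $C^\infty$. Unlike \cite{DL20,LZ}, it does not give an estimate without loss in a fixed Sobolev space. We prove that \eqref{threshold} is sharp only for fixed $\sigma$. Theorem~\ref{thm2} does not exclude convergence in weak norms.
\end{rem}

\subsection{Structure of the proofs}

\subsubsection{The resonant wavenumber}
If sound gives the surface the normal velocity $b(t)=\delta\cos(\pi t/\ep)$, a ripple of wavenumber $n\gg1$ obeys, to leading order, $\psi''+n(\sigma n^2+b')\psi=0$. Resonance occurs for $n$ of order
\[
k:=(\sigma\ep^2)^{-1/3},
\]
with a growth rate of order $\delta k$. Smooth data contain $O(\ep^\infty)$ at this wavenumber. One therefore expects stability exactly when $e^{\delta k}$ is bounded by a power of $1/\ep$.

\subsubsection{The linear estimate}
Proposition~\ref{prop.key} shows that no linearized solution grows faster than $e^{C(1+\delta k)t}$, on a general domain and with vorticity. The energy norm is unsuitable for this, because a change of shape shifts the acoustic frequencies and so produces terms of size $\delta/\ep$. We work half a derivative below the energy, in the scale defined by the energy itself. This norm measures wave action. In it, a normal form applied to the time frequencies below $1/\ep$ gives the rate $\delta k$.

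Higher derivatives then cost only powers of $1/\ep$. We obtain them from time-differentiated energy estimates and elliptic theory, as in \cite{Sch86,CHS}. A Nash--Moser iteration \cite{Ham82}, a method used for compressible liquids in \cite{Lin05,Tr09}, then converts sufficiently accurate approximate solutions into exact ones.

\subsubsection{The approximate solutions}
Section~\ref{sec.conv} constructs approximate solutions for arbitrary data of amplitude $\delta$, by an expansion in $\delta/\sqrt\ep$. Section~\ref{sec.inst} constructs approximate solutions that contain a growing ripple. The use of high-order approximate solutions to prove nonlinear instability follows Grenier \cite{Gr00}. Appendix~\ref{app} treats the compatibility conditions.

\section{Preliminaries}

\subsection{Notation}
We assume throughout that $\ep$ is small and
\begin{equation}\label{standing}
\ep\le\delta\le|\log\ep|^2/k .
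\end{equation}
It follows that $\sigma\ge\ep^2$, $\delta\le\ep^{3/5}$ and $\delta\sigma^{-1/3}\le1$. Constants implicit in $\lesssim$ and $\approx$ are independent of $\ep$. The norms of $H^s(\Omega)$ and $H^s(\Gamma)$ are $\norm{\cdot}_s$ and $|\cdot|_s$. For functions of $(t,y)$, the norm $\norm{\cdot}_{C^j}$ includes time derivatives. We write $\zeta_N=\zeta\cdot N$ on $\Gamma$. The induced metric, area element and second fundamental form of $\eta(t,\Gamma)$ are $g$, $dS_\eta$ and $\II$. A smooth function is \emph{flat} if all its derivatives vanish at $t=0$.

\subsection{The linearized equations}
Define
\begin{gather*}
M=\mu^{-1}\nabla\eta^T\nabla\eta,\qquad G=\mu^{-1}(\nabla\eta^T\nabla\eta_t-\nabla\eta_t^T\nabla\eta),\qquad e=\frac{\rho}{\mu\,\varrho'(\ep^2h)},\\
w=\frac1{\mu|\nabla\eta^{-T}N|},\qquad a=w\,n\cdot\eta_{tt},\qquad \cJ\psi=a\psi-\frac\sigma\rho(\Delta_g+|\II|^2)(w\psi),
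\end{gather*}
and let $L=(L_1,L_2)$ be given by
\begin{equation}\label{L}
L_1\zeta=(M\zeta_t+G\zeta)_t-\ep^{-2}\nabla(e\Div\zeta),\qquad L_2\zeta=-\ep^{-2}e\Div\zeta-\cJ\zeta_N .
\end{equation}
Note that $dS=\rho w\,dS_\eta$, so $\cJ$ is symmetric in $L^2(\Gamma)$. Also $\mu G_t$ is the antisymmetrized gradient of $F_1(\eta)$.

\begin{lem}\label{lem.lin}
Let $X=\zeta/\mu$ and $\xi=X\cdot\nabla\eta$. On $\Gamma$, let $X^\top$ be the tangent field with $\xi=X^\top\cdot\nabla\eta+(\xi\cdot n)n$. Then $\xi\cdot n=w\zeta_N$ and
\begin{align*}
F_1'(\eta)\xi-L_1\zeta&=\nabla(X\cdot F_1),\\
F_2'(\eta)\xi-L_2\zeta&=X^\top\!\cdot\nabla F_2+w\zeta_N\,n\cdot\nabla\eta^{-T}F_1+\Big(\beta'(H)-\frac\sigma\rho\Big)(\Delta_g+|\II|^2)(w\zeta_N).
\end{align*}
The factor $\beta'(H)-\sigma/\rho=\sigma/\varrho(\ep^2\beta(H))-\sigma/\varrho(\ep^2h)$ is a smooth multiple of $F_2$.
\end{lem}

\begin{proof}
The variation of $J$ is $\Div(JX)=\Div(\zeta/\rho)$. Hence the variation of $h$ is $-\ep^{-2}e\Div\zeta+X\cdot\nabla h$. Put $A_i=\p_i\eta\cdot\eta_{tt}$. The variation of $A_i$ is
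\[
\big((M\zeta_t)_t+G\zeta_t\big)_i+X^j\p_jA_i+A_j\p_iX^j .
\]
The last two terms equal $(G_t\zeta)_i+\p_i(X\cdot A)$, which gives the first identity. The second follows from the variation $-(\Delta_g+|\II|^2)(\xi\cdot n)+X^\top\cdot\nabla H$ of $H$, and from
\[
X\cdot\nabla h=X^\top\cdot\nabla h+(\xi\cdot n)\,n\cdot(\nabla\eta^{-T}F_1-\eta_{tt}).\qedhere
\]
\end{proof}

\subsection{General inequalities}

\begin{lem}[Normal traces with a parameter]\label{lem.trace}
For $\kappa\ge1$,
\begin{align}
|z_N|_{-1/2}&\lesssim\kappa^{1/2}\norm z_0+\kappa^{-1/2}\norm{\Div z}_0,\label{tr1}\\
|z_N|_0&\lesssim\kappa^{1/2}\norm z_0+\kappa^{-1/2}\norm{\Div z}_0+\kappa^{-1}|z_N|_1.\label{tr2}
\end{align}
\end{lem}

\begin{proof}
Each $\psi\in H^{1/2}(\Gamma)$ has an extension with $\norm{\nabla\tilde\psi}_0+\kappa\norm{\tilde\psi}_0\lesssim|\psi|_{1/2}+\kappa^{1/2}|\psi|_0$. In a boundary chart one applies the Fourier multiplier $e^{-y_3(\kappa+|D'|)}$. With $A=\norm z_0+\kappa^{-1}\norm{\Div z}_0$, the divergence theorem gives
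\[
|\langle z_N,\psi\rangle|\lesssim A\,(|\psi|_{1/2}+\kappa^{1/2}|\psi|_0).
\]
This proves \eqref{tr1}. The choice $\psi=z_N$ gives $|z_N|_0\lesssim\kappa^{1/2}A+A^{2/3}|z_N|_1^{1/3}$, and \eqref{tr2} follows from Young's inequality.
\end{proof}

\begin{lem}[An elliptic estimate]\label{lem.ell}
Let $M(y)$ be smooth, symmetric and positive definite, and let $M\zeta=Y+\nabla\chi$ with $\zeta\in L^2$. For each integer $m\ge0$,
\begin{multline*}
\norm\zeta_{m+1}\le C\Big(\norm Y_{m+1}+\norm{\Div\zeta}_m+|\zeta_N|_{m+1/2}\\
+\sum_{i=1}^{m+1}\norm M_{C^i}\big(\norm\zeta_{m+1-i}+\norm Y_{m+1-i}\big)\Big).
\end{multline*}
The constant depends only on $m$, $\Omega$ and the $L^\infty$ norms of $M^{\pm1}$. If $\chi|_\Gamma=0$, the term containing $\zeta_N$ can be omitted.
\end{lem}

\begin{proof}
The function $\chi$ solves $\Div(M^{-1}(\nabla\chi+Y))=\Div\zeta$ with the Neumann condition $N\cdot M^{-1}(\nabla\chi+Y)=\zeta_N$, or with the Dirichlet condition. Follow the usual regularity proof in a fixed atlas of $\overline\Omega$: estimate tangential difference quotients by the energy identity, and recover normal derivatives from the equation. Only ellipticity enters at top order. By the Leibniz rule and interpolation, the terms in which a derivative falls on $M^{\pm1}$, a cutoff or a chart are bounded by the displayed sum.
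\end{proof}

In our applications $Y$ is a time integral of a smooth matrix times $\zeta$, plus a known function. Solving the boundary value problem then gives a Volterra equation for $\zeta$, which is uniquely solvable both in $L^2$ and in $H^{m+1}$. So the $H^{m+1}$ regularity of $\zeta$ need not be assumed in advance.

\section{From approximate to exact solutions}\label{sec.lin}

\subsection{Admissible flow maps}

\begin{defn}\label{def.adm}
Let $C_0\ge1$ and $\nu>2$. A smooth pair $(\eta,\mu)$ on $[0,T]$ is \emph{admissible} if the following bounds hold uniformly in time.
\begin{enumerate}[label=(A\arabic*)]
\item $\ep\le T\le C_0$ and $\delta kT\le C_0|\log\ep|$.
\item The functions $\nabla\eta$, $\nabla\eta_t$, $\mu^{\pm1}$, $G_t$, $(\rho-1)/\ep$ and $H$ are bounded by $C_0$. The traces of $\nabla\eta$, $\nabla\eta_t$ and $\mu$ are bounded by $C_0$ in $W^{1,\nu}(\Gamma)$.
\item On $\Gamma$ we have $\eta_t=U+W$, where
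\[
|U_t|+|U_{tt}|\le C_0,\qquad \sum_{j=0}^2\norm{(\ep\p_t)^jW}_{W^{1,\nu}(\Gamma)}\le C_0\delta,
\]
and either $\sigma\ge1/C_0$ or $n\cdot U_t\ge1/C_0$.
\end{enumerate}
The pair is \emph{tempered to order $K$} if $\norm{(\eta,\mu)}_{C^j}\le\ep^{-j-1}$ for $j\le K$.
\end{defn}

If an admissible pair is tempered to order $5$, every pair within $\ep^{10}$ of it in $C^5$ is admissible with constant $2C_0$. In this section constants may depend on $C_0$ and $\nu$. We write $A\preceq B$ if $A\le\ep^{-m}B$, where $m$ depends only on $C_0$, $\nu$ and the orders of the norms involved. Since $\ep<1/2$, this notation absorbs constants, as well as powers of $1/\sigma$ and $1/T$.

\subsection{The energy scale}
Let $V$ be the Hilbert space of vector fields with finite norm
\[
\norm z_{(1)}^2=\norm z_0^2+\ep^{-2}\norm{\Div z}_0^2+|z_N|_0^2+\sigma|z_N|_1^2 .
\]
Let $\Lambda\ge1$ be the self-adjoint operator in $L^2(\Omega)$ with domain $V$ and $\norm{\Lambda z}_0=\norm z_{(1)}$. It does not depend on time. For $|\theta|\le1$, let $V_\theta$ be the space with norm $\norm z_{(\theta)}=\norm{\Lambda^\theta z}_0$, so that $V_{-1}=V'$. Define
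\begin{align*}
\sE(z,z')&=\ep^{-2}\!\int_\Omega e\Div z\Div z'+\sigma\!\int_\Gamma\!\big(\nabla_g(wz_N)\cdot\nabla_g(wz_N')-|\II|^2w^2z_Nz_N'\big)dS_\eta,\\
B[c](z,z')&=\int_\Gamma c\,z_Nz_N'\,dS .
\end{align*}
We identify forms with operators $V\to V'$. The weak form of $L\zeta=(f,0)$ is
\begin{equation}\label{weak}
(M\zeta_t+G\zeta)_t+(\sE+B[a])\zeta=f .
\end{equation}
Let $\Pi$ be the spectral projection of $\Lambda$ onto $[1,\sigma^{-1}\ep^{-3}]$, and set
\[
B_\Pi[c]=\Pi B[c]\Pi,\qquad \norm z_*=\ep^{-1/6}\norm z_0+\ep^{1/3}\norm z_{(1/2)} .
\]

\begin{lem}\label{lem.bil}
We have
\begin{gather}
|z_N|_0\lesssim\sigma^{-1/2}\ep^{-1}\norm z_0+\ep^2\norm z_{(1)},\qquad|((1-\Pi)z)_N|_0\lesssim\ep^2\norm z_{(1)},\label{high}\\
|B_\Pi[c](z,z')|\lesssim\sigma^{-1/3}\norm c_{L^\infty}\norm z_{(1/2)}\norm{z'}_{(1/2)},\label{bil1}\\
|B_\Pi[c](z,z')|\lesssim\sigma^{-1/3}\norm c_{W^{1,\nu}}\norm z_{(1/2)}\norm{z'}_*.\label{bil2}
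\end{gather}
\end{lem}

\begin{proof}
The bounds \eqref{high} follow from \eqref{tr2} with $\kappa=\sigma^{-1}\ep^{-2}$. For dyadic $1\le\omega\le\sigma^{-1}\ep^{-3}$, let $z^\omega=1_{[\omega,2\omega)}(\Lambda)\Pi z$. Then $\norm{\Div z^\omega}_0\lesssim\ep\omega\norm{z^\omega}_0$ and $|z^\omega_N|_1\lesssim\sigma^{-1/2}\omega\norm{z^\omega}_0$. Use \eqref{tr2} with $\kappa=(\omega^2/\sigma)^{1/3}\ge\ep\omega$, and \eqref{tr1} with $\kappa=1+\ep\omega$. This gives
\[
|z_N^\omega|_0\lesssim\sigma^{-1/6}\omega^{1/3}\norm{z^\omega}_0,\qquad|z^\omega_N|_{-1/2}\lesssim(1+\ep\omega)^{1/2}\norm{z^\omega}_0 .
\]
Summing the first bound proves \eqref{bil1}. By interpolation,
\[
|z_N^\omega|_{1/2}\lesssim\sigma^{-1/3}\omega^{2/3}\norm{z^\omega}_0,\qquad|z^\omega_N|_{-1/4}\lesssim\sigma^{-1/12}\omega^{1/6}(1+\ep\omega)^{1/4}\norm{z^\omega}_0 .
\]
Summing the last bound separately over $\omega\le1/\ep$ and $\omega>1/\ep$ gives $|(\Pi z)_N|_{-1/4}\lesssim\sigma^{-1/12}\norm z_*$. For $\omega\le\omega'$,
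\[
|\langle z_N^\omega,z_N^{\omega'}\rangle_{H^{1/4}}|\le|z_N^\omega|_{1/2}|z_N^{\omega'}|_0\lesssim\sigma^{-1/2}(\omega/\omega')^{1/6}\norm{z^\omega}_{(1/2)}\norm{z^{\omega'}}_{(1/2)} .
\]
Schur's test gives $|(\Pi z)_N|_{1/4}\lesssim\sigma^{-1/4}\norm z_{(1/2)}$. Since $\nu>2=\dim\Gamma$, multiplication by $c\in W^{1,\nu}$ is bounded on $L^2$ and $H^1$, hence on $H^{1/4}$. Duality between $H^{1/4}$ and $H^{-1/4}$ proves \eqref{bil2}.
\end{proof}

\subsection{The growth rate of the linearized flow}

\begin{prop}\label{prop.key}
Let $(\eta,\mu)$ be admissible, and let $\zeta\in C^\infty([0,T];V)$ solve \eqref{weak} with zero initial data. Then
\[
\sup_{[0,T]}\norm{\zeta}_{(1/2)}\le Ce^{C(1+\delta k)T}\int_0^T\norm f_0 .
\]
\end{prop}

We prove this in three steps.

\subsubsection*{Step 1: The slowly varying part}
Write $a=a_0+b_t+a_1$, where $a_0=wn\cdot U_t$, $b=wn\cdot W$ and $a_1=-(wn)_t\cdot W$. Since $W^{1,\nu}(\Gamma)$ is an algebra, (A2) and (A3) give
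\begin{equation}\label{abounds}
\begin{gathered}
|a_0|+|\p_ta_0|\lesssim1,\qquad |a-a_0|+\ep|\p_t(a-a_0)|\lesssim\delta/\ep,\\
\norm b_{W^{1,\nu}}+\ep\norm{b_t}_{W^{1,\nu}}+\norm{a_1}_{L^\infty}\lesssim\delta .
\end{gathered}
\end{equation}
Set $\sA=\sE+B[a]-B_\Pi[a-a_0]$. We claim that
\begin{equation}\label{garding}
|\sA(z,z)|+|\sA_t(z,z)|\lesssim\norm z_{(1)}^2,\qquad\sA(z,z)+C_1\norm z_0^2\gtrsim\norm z_{(1)}^2 .
\end{equation}
Consider first $\sE+B[a_0]$. The functions $\nabla_g w$ and $\II$, and their first time derivatives, are bounded in $L^\nu(\Gamma)$. The embedding of $H^1(\Gamma)$ in $L^{2\nu/(\nu-2)}(\Gamma)$ is compact. This gives the upper bounds, and also
\[
\sE(z,z)\ge c\ep^{-2}\norm{\Div z}_0^2+c\sigma|z_N|_1^2-C\sigma|z_N|_0^2 .
\]
By \eqref{tr2}, $\sigma|z_N|_0^2\lesssim\kappa\norm z_0^2+\kappa^{-1}\norm z_{(1)}^2$, so the last term is absorbed for large fixed $\kappa$. If $\sigma\ge1/C_0$, then $B[a_0]$ is absorbed in the same way. Otherwise $a_0\gtrsim1$, and $B[a_0]$ controls $|z_N|_0^2$. Finally, by \eqref{high} and \eqref{abounds}, the form $(B-B_\Pi)[a-a_0]$ has norm $\lesssim\ep\delta$ on $V$, and its time derivative has norm $\lesssim\delta$. This proves \eqref{garding}.

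Now consider the system
\begin{equation}\label{free}
\zeta_t=M^{-1}(v-G\zeta),\qquad v_t=-\sA\zeta .
\end{equation}
Put $\tilde\sA=\sA+C_1$. By \eqref{garding} and the bounds for $M_t$, $G$ and $G_t$, each of the quantities
\[
\langle M\zeta_t,\zeta_t\rangle+\tilde\sA(\zeta,\zeta),\qquad\langle M\zeta,\zeta\rangle+\langle\tilde\sA^{-1}v,v\rangle
\]
has a time derivative bounded by a constant times itself. In the second quantity the terms $\pm2\langle v,\zeta\rangle$ cancel. The Galerkin method \cite[Chapter 3]{LM72} therefore gives a propagator for \eqref{free} which is uniformly bounded on $V_1\times V_0$ and on $V_0\times V_{-1}$. By interpolation it is uniformly bounded on $V_{1/2}\times V_{-1/2}$.

\subsubsection*{Step 2: A cutoff at the acoustic frequency}
Let $\sQ(t)=(M+\ep^2\Lambda^2)^{-1}$ and $\sP=\sQ M$. The form $M+\ep^2\Lambda^2$ is comparable to $\norm z_0^2+\ep^2\norm z_{(1)}^2$. Hence $\sQ:V_{-\theta}\to V_{\theta'}$ has norm $\lesssim\ep^{-\theta-\theta'}$ for $\theta,\theta'\in[0,1]$.

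The operator $1-\sP$ is bounded on $V_0$. Since it equals $\ep^2\sQ\Lambda^2$, it is also bounded on $V_1$, and it maps $V_1$ to $V_0$ with norm $\lesssim\ep$. By interpolation it is bounded on $V_{1/2}$ and maps $V_{1/2}$ to $V_0$ with norm $\lesssim\ep^{1/2}$. Using also $\sP_t=\sQ M_t(1-\sP)$, we obtain
\begin{equation}\label{PQ}
\begin{gathered}
\norm{\sP z}_{(1/2)}+\norm{\sP_tz}_{(1/2)}\lesssim\norm z_{(1/2)},\\
\norm{(1-\sP)z}_*\lesssim\ep^{1/3}\norm z_{(1/2)},\qquad\norm{\sQ v}_*\lesssim\ep^{-2/3}\norm v_{(-1/2)} .
\end{gathered}
\end{equation}

\subsubsection*{Step 3: The normal form}
Let $\zeta$ solve \eqref{weak}, and define
\[
v=M\zeta_t+G\zeta,\qquad\sK=\sP^*B_\Pi[b]\sP,\qquad\tilde v=v+\sK\zeta .
\]
By \eqref{bil1}, $\norm{\sK\zeta}_{(-1/2)}\lesssim\delta\sigma^{-1/3}\norm\zeta_{(1/2)}\le\norm\zeta_{(1/2)}$. We have $\sP^*=M\sQ$ and $\sP\zeta_t=\sQ(v-G\zeta)$. Thus $(\zeta,\tilde v)$ solves \eqref{free} with the sources
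\begin{align*}
r_1&=-\sQ B_\Pi[b]\sP\zeta,\\
r_2&=f+\sP^*B_\Pi[b]\sQ(v-G\zeta)+(\sK_t-B_\Pi[b_t])\zeta-B_\Pi[a_1]\zeta
\end{align*}
in its first and second equations. By \eqref{bil2} and \eqref{PQ},
\[
|B_\Pi[b](\sP z,\sQ v')|\lesssim\delta\sigma^{-1/3}\ep^{-2/3}\norm z_{(1/2)}\norm{v'}_{(-1/2)}=\delta k\norm z_{(1/2)}\norm{v'}_{(-1/2)} .
\]
This bounds $r_1$ in $V_{1/2}$, and the second term of $r_2$ in $V_{-1/2}$. Next,
\[
\sK_t-B_\Pi[b_t]=\sP_t^*B_\Pi[b]\sP+\sP^*B_\Pi[b]\sP_t-(1-\sP)^*B_\Pi[b_t]-\sP^*B_\Pi[b_t](1-\sP).
\]
As maps $V_{1/2}\to V_{-1/2}$, the first two terms and $B_\Pi[a_1]$ have norm $\lesssim\delta\sigma^{-1/3}$, by \eqref{bil1}. The last two have norm $\lesssim\sigma^{-1/3}(\delta/\ep)\ep^{1/3}=\delta k$, by \eqref{bil2} and \eqref{PQ}. Therefore
\[
\norm{r_1}_{(1/2)}+\norm{r_2}_{(-1/2)}\lesssim\norm f_0+\delta k\big(\norm\zeta_{(1/2)}+\norm{\tilde v}_{(-1/2)}\big).
\]
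Duhamel's formula, Step 1 and Gronwall's inequality prove Proposition~\ref{prop.key}.\qed

\subsection{Tame estimates}
Set $d=7$.

\begin{prop}\label{prop.tame}
Let $(\eta,\mu)$ be admissible, with $\norm{(\eta,\mu)}_{C^5}\le2\ep^{-6}$. For each flat $f=(f_1,f_2)$, the equation $L\zeta=f$ has a unique flat solution. For all $j\ge0$,
\[
\norm\zeta_{C^j}\preceq\norm f_{C^{j+d}}+\norm{(\eta,\mu)}_{C^{j+d}}\norm f_{C^d}.
\]
\end{prop}

\begin{proof}
Put $\fA_i=\norm{(\eta,\mu)}_{C^{i+5}}$ and $\fT_i=\norm f_{C^{i+5}}+\fA_i\norm f_{C^5}$. The coefficients of $L$ involve at most three derivatives of $(\eta,\mu)$, so their $C^{i+2}$ norms are $\preceq\fA_i$. Since $\fA_0\preceq1$, interpolation gives
\begin{equation}\label{convex}
\fA_i\fT_j\preceq\fT_{i+j}.
\end{equation}
Extend $-\ep^2(f_2/e)N$ along normals to a collar of $\Gamma$, and multiply it by a cutoff and by the signed distance to $\Gamma$. The resulting field $\zeta^\flat$ vanishes on $\Gamma$, and satisfies $L_2\zeta^\flat=f_2$ and $\norm{\zeta^\flat}_{C^{i+2}}\preceq\fT_i$. After subtracting it, we have to solve \eqref{weak} with a flat source, again called $f$, such that $\norm f_{C^i}\preceq\fT_i$.

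For fixed $\ep$, the Galerkin method applied to \eqref{weak} and its time derivatives gives a unique solution in $C^\infty([0,T];V)$ that vanishes to infinite order at $t=0$. By (A1) and Proposition~\ref{prop.key}, $\sup\norm\zeta_0\preceq\fT_0$. In the rest of the proof, Gronwall's inequality is used only with rates independent of $\ep$.

\emph{Time derivatives.} Let $E_j=\norm{\p_t^{j+1}\zeta}_0+\norm{\p_t^j\zeta}_{(1)}$. We show by induction that $\sup E_j\preceq\fT_j$. By Step 1 above and \eqref{high}, the form $\sF=\sE+B[a]$ satisfies
\begin{equation}\label{Fbounds}
\sF(z,z)+C\ep^{-6}\norm z_0^2\gtrsim\norm z_{(1)}^2,\qquad|\sF_t(z,z)|\lesssim\norm z_{(1)}^2+\ep^{-6}\norm z_0^2 .
\end{equation}
The field $z=\p_t^j\zeta$ solves
\[
Mz_{tt}+((j+1)M_t+G)z_t+\sF z=f^{(j)}-\sum_{i=1}^j\binom ji(\p_t^i\sF)\,\p_t^{j-i}\zeta .
\]
Here $f^{(j)}$ consists of $\p_t^jf$ and the remaining Leibniz terms of $\p_t^{j+1}(M\zeta_t+G\zeta)$, which contain at most $j$ time derivatives of $\zeta$. By induction and \eqref{convex}, $\norm z_0+\norm{f^{(j)}}_0\preceq\fT_j$.

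Test with $z_t$, and integrate the terms in the sum by parts in time. The only terms quadratic in $E_j$ are multiples of $\langle M_tz_t,z_t\rangle$ and $\sF_t(z,z)$. Every other term, including those at the endpoint, is $\preceq\fT_jE_j$. By \eqref{Fbounds} and Young's inequality,
\[
E_j(t)^2\le C_j\int_0^tE_j^2+\ep^{-m_j}\fT_j^2,
\]
with $C_j$ and $m_j$ independent of $\ep$. This closes the induction.

\emph{Space derivatives.} We show by induction on $m$ that $\sup\norm{\p_t^j\zeta}_m\preceq\fT_{j+m}$ for all $j$. Suppose this holds up to $m$. Then
\begin{equation}\label{divtrace}
\norm{\p_t^j\Div\zeta}_m+|\p_t^j\zeta_N|_{m+1}\preceq\fT_{j+m+1}.
\end{equation}
For $m=0$ this is the bound for $E_j$. For $m\ge1$, the equation $L_1\zeta=f$ bounds $\p_t^j\nabla(e\Div\zeta)$ in $H^{m-1}$. The equation $L_2\zeta=0$ is then a second-order elliptic equation for $\zeta_N$, whose right-hand side is bounded in $H^{m-1}(\Gamma)$ together with its time derivatives. The commutators are controlled by \eqref{convex}.

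Two time integrations of $L_1\zeta=f$ give
\begin{equation}\label{volterra}
M\zeta=Y+\nabla\chi,\qquad Y=\int_0^t\Big((M_t-G)\zeta+\int_0^{t'}f\Big)dt' .
\end{equation}
Since $M_t-G$ is uniformly bounded, Lemma~\ref{lem.ell} and \eqref{divtrace} yield
\[
\norm{\zeta(t)}_{m+1}\le C_m\int_0^t\norm\zeta_{m+1}+\ep^{-m'}\fT_{m+1},
\]
with $C_m$ and $m'$ independent of $\ep$. This settles $j=0$. For $j\ge1$, apply $\p_t^j$ to \eqref{volterra} and use Lemma~\ref{lem.ell} for $\p_t^j\zeta$. The remaining terms contain only $\p_t^i\zeta$ with $i<j$, so induction on $j$ suffices. Sobolev embedding completes the proof.
\end{proof}

\subsection{The Nash--Moser iteration}

\begin{prop}\label{prop.NM}
Given $C_0$, $\nu$ and an integer $s$, there is $K$ such that the following holds for small $\ep$. Suppose that $(\eta_a,\mu)$ is admissible and tempered to order $K$, that $F(\eta_a)$ is flat, and that $\norm{F(\eta_a)}_{C^K}\le\ep^K$. Then there is a unique smooth solution of $F(\eta)=0$ on $[0,T]$ with the same initial data as $\eta_a$. It satisfies $\norm{\eta-\eta_a}_{C^s}\le\ep^s$.
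\end{prop}

\begin{proof}
We use smoothing operators $S_\theta$ that preserve flatness. Extend a flat function by zero to $t<0$, and by Seeley's operator \cite{Se64} across $\Gamma$ and $t=T$. Then convolve at scale $1/\theta$ with a Schwartz kernel that is supported in $t\ge0$, has integral one, and has vanishing higher moments.

Starting from $\eta^0=\eta_a$, define
\[
\eta^{n+1}=\eta^n+S_{\theta_n}\xi^n,\qquad\theta_{n+1}=\theta_n^{3/2}.
\]
Here $\xi^n=\mu^{-1}\zeta^n\cdot\nabla\eta^n$, and $\zeta^n$ solves $L\zeta^n=-F(\eta^n)$ with coefficients formed from $\eta^n$. Set
\[
s_1=\max(s,22d),\qquad e_n=\norm{F(\eta^n)}_{C^d},\qquad N_n^j=\norm{(\eta^n,\mu)}_{C^{j+2d}}.
\]
As long as $\norm{\eta^n-\eta_a}_{C^{s_1}}\le\ep^{s_1}$, Proposition~\ref{prop.tame} gives $\norm{\xi^n}_{C^0}\preceq e_n$ and $\norm{\xi^n}_{C^j}\preceq N_n^j$. In particular $\xi^n$ and $F(\eta^n)$ are $\preceq1$ in $C^{20d}$, hence $\preceq e_n^{9/10}$ in $C^{2d}$. Taylor's formula and Lemma~\ref{lem.lin} then give
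\[
e_{n+1}\preceq e_n^{9/5}+\theta_n^{2d-j}N_n^j,\qquad N_{n+1}^j\preceq\theta_n^{2d}N_n^j .
\]

Take $j=(4d+6)s_1$. Choose $\theta_0=\ep^{-m}$ so large that $\ep^{-s_1}$, $N_0^j$, and the implicit factors in these estimates and in the interpolation inequalities up to order $j$, are at most $\theta_0/2$. Let $K=\max(4m,j+2d)$. Induction gives
\[
e_n\le\theta_n^{-4},\qquad N_n^j\le\theta_n^{4d+2},\qquad\norm{S_{\theta_n}\xi^n}_{C^{s_1}}\le\theta_n^{-1}.
\]
The third bound follows from the first two, by interpolation between the bound $\theta_n^{-3}$ in $C^0$ and the bound $\theta_n^{4d+3}$ in $C^j$. It keeps the iterates within $\ep^{s_1}$ of $\eta_a$, and they converge to a solution $\eta$. For any larger $j$, the implicit factors are less than $\theta_n$ when $n$ is large. Hence $N_n^j\le C_{j,\ep}\theta_n^{4d+2}$, and interpolation gives convergence in $C^\infty$.

If $\eta+\xi$ is another smooth solution with the same data, then $\xi$ is flat and $F'(\eta)\xi$ is quadratic in $\xi$. The proof of Proposition~\ref{prop.tame} on $[0,t]$ gives
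\[
\norm\xi_{C^0}\le C\norm\xi_{C^{2d}}^2\le C'\norm\xi_{C^0}^{3/2}.
\]
The constants are independent of $t$, because $\xi$ extends smoothly by zero to negative times. By continuity in $t$, $\xi=0$.
\end{proof}

\section{The incompressible limit up to the threshold}\label{sec.conv}

In this section we prove Theorem~\ref{thm1}. Let $\bar M$, $\bar G$, $\bar a$ and $\bar\cJ$ be formed from $\bar\eta$, with $\mu=\bar J$ and $\rho=1$.

Let $\cS$ be the space of families $f$ such that each $(\ep\p_t)^jf$ is bounded in each $L^\infty(0,T;C^i)$ as $\ep\to0$. Define $\cS^1$ in the same way with $L^1(0,T;C^i)$. Then $\ep\cS^1\subset\cS\subset\cS^1$, and a flat $f$ with $f_t\in\cS^1$ belongs to $\cS$.

\subsection{Two linear problems}

\begin{lem}[The acoustic problem]\label{lem.ac}
For flat $f\in\cS^1$ there is a flat solution $(z,q)\in\cS$ of
\[
\bar Mz_t+\bar Gz-\ep^{-1}\nabla q=f,\qquad\bar Jq_t-\ep^{-1}\Div z=0,\qquad q|_\Gamma=0.
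\]
\end{lem}

\begin{proof}
Eliminating $q$ gives \eqref{weak} with source $f_t$, posed in $H(\Div)$ and without boundary forms. For fixed $\ep$, a smooth flat solution is obtained as in Proposition~\ref{prop.tame}, using the Dirichlet case of Lemma~\ref{lem.ell}.

The singular terms are skew-adjoint and commute with $\p_t$. The commutator of $(\ep\p_t)^j$ with $\bar M\p_t+\bar G$ is a combination of the $(\ep\p_t)^i$, $i\le j$, with bounded coefficients. So the energy identity bounds all $(\ep\p_t)^j(z,q)$ in $L^\infty L^2$.

If they are all bounded in $L^\infty H^m$, the equations bound $(\ep\p_t)^j(\nabla q,\Div z)$ in the same space. Moreover $\bar Mz=Y+\nabla\chi$, where $Y=\int_0^t((\bar M_t-\bar G)z+f)$ and $\chi=\ep^{-1}\int_0^tq$ vanishes on $\Gamma$. Lemma~\ref{lem.ell} and Gronwall's inequality bound $z$ in $L^\infty H^{m+1}$. Induction on $j$ does the same for $(\ep\p_t)^jz$.
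\end{proof}

\begin{lem}[The incompressible problem]\label{lem.slow}
For flat $f\in\cS^1$ on $\Gamma$ there is a flat solution of
\[
\bar M\zeta_t+\bar G\zeta-\nabla\phi=0,\quad\Div\zeta=0\quad\text{in }\Omega,\qquad\phi_t+\bar\cJ\zeta_N=f\quad\text{on }\Gamma,
\]
with $\zeta,\zeta_t,\phi\in\cS$ and $\phi_t\in\cS^1$.
\end{lem}

\begin{proof}
The constraint determines $\phi$ from $Z=(\zeta,\phi|_\Gamma)$ through the Dirichlet problem for $\Div\bar M^{-1}(\nabla\phi-\bar G\zeta)=0$. The system thus reads $Z_t=\mathcal A(t)Z+(0,f)$. The operator $\mathcal A$ and its time derivatives are uniformly bounded with a finite loss of space derivatives.

Consider first a general flat source $(g_1,g_2)$ with $\Div g_1=0$. We claim that each $C^j$ norm of $Z$ is uniformly bounded by some $C^{j'}$ norm of the source. Differentiating the equation for $\zeta$ gives \eqref{weak} on $V\cap\ker\Div$, with interior source $(\bar Mg_1)_t$ and boundary source $g_2$. The function $\phi_t$ is the Lagrange multiplier. The form and all its time derivatives are uniformly bounded, and by \eqref{taylor} it satisfies the lower bound in \eqref{garding}. The Galerkin method gives a solution with uniform bounds for all $\p_t^j\zeta$ in $V$.

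Suppose that all $\p_t^j\zeta$ are bounded in $H^m$. The interior equation then bounds all $\p_t^j\phi_t$ in $H^{m+1}$; the mean is controlled by integrating the boundary condition over $\Gamma$. By \eqref{taylor}, $\bar\cJ$ is elliptic with a parameter:
\[
|\psi|_s+\sigma|\psi|_{s+2}\lesssim|\bar\cJ\psi|_s+|\psi|_0 .
\]
Hence all $\p_t^j\zeta_N$ are bounded in $H^{m+1/2}(\Gamma)$. Lemma~\ref{lem.ell}, applied as in \eqref{volterra}, bounds all $\p_t^j\zeta$ in $H^{m+1}$. This proves the claim.

For $f\in\cS^1$, set $Y_1=\int_0^t(0,f)$ and $Y_{i+1}=\int_0^t\mathcal AY_i$. Then $Y_i$ and its first $i-1$ time derivatives are $O(1)$. The difference $Z-Y_1-\dots-Y_i$ solves the system with source $\mathcal AY_i$. Since $i$ is arbitrary, the claim gives $Z=O(1)$. The remaining assertions follow from the equation and $\ep\cS^1\subset\cS$.
\end{proof}

\subsection{The approximate solution}

\begin{prop}\label{prop.app}
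Assume the hypotheses of Theorem~\ref{thm1}. For each $K$ there is a map $\eta_a=\bar\eta+\xi$ with the given initial data, such that $\xi\in\sqrt\ep\delta\cS$, $\xi_t\in\delta\cS$, $\rho-1\in\ep\delta\cS$, and $F(\eta_a)$ is flat and belongs to $\ep^K\cS$. For small $\ep$ the pair $(\eta_a,\mu)$ is admissible, with $\nu=4$ and with $C_0$ independent of $K$.
\end{prop}

We prove this in four steps.

\subsubsection*{Step 1: Weber's form of the equations}
For unknowns $Z=(\zeta,\phi)$, set
\[
\xi=\bar J^{-1}\zeta\cdot\nabla\bar\eta,\qquad\eta=\bar\eta+\xi,\qquad\fh=\bar p+\bar J^{-1}\zeta\cdot\nabla\bar p-\phi_t+\tfrac12|\xi_t|^2 .
\]
With a time-independent field $m_0$ to be chosen, define
\begin{gather*}
\cW_1=\bar M\zeta_t+\bar G\zeta-\nabla\phi+\nabla\xi^T\xi_t-m_0,\\
\cW_2=J\varrho(\ep^2\fh)-\mu,\qquad\cW_3=(\fh-\beta(H))|_\Gamma .
\end{gather*}
We have
\[
\nabla\eta^T\eta_t=\nabla\bar\eta^T\bar\eta_t+\nabla(\bar\eta_t\cdot\xi+\phi)+m_0+\cW_1 .
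\]
Differentiating in time and using the equation for $\bar\eta$ gives $\p_t\cW_1=\nabla\eta^T\eta_{tt}+\nabla\fh$. Consequently
\begin{equation}\label{FW}
F_1(\eta)=\p_t\cW_1+\nabla(h-\fh),\qquad F_2(\eta)=\cW_3+(h-\fh),
\end{equation}
and $h-\fh$ is a smooth multiple of $\ep^{-2}\cW_2$.

Write $\cW=\cL+\cN$, where
\[
\cL Z=\big(\bar M\zeta_t+\bar G\zeta-\nabla\phi,\ \ \Div\zeta-\ep^2\bar J\phi_t,\ \ -\phi_t-\bar\cJ\zeta_N\big).
\]
The computation in Lemma~\ref{lem.lin} gives
\begin{align*}
\cN_1&=\nabla\xi^T\xi_t-m_0,\\
\cN_2&=\bar J-\mu+(J-\bar J-\Div\zeta)+(J-\bar J)\ep^2\fh+\bar J\ep^2(\fh+\phi_t)+J\big(\varrho(\ep^2\fh)-1-\ep^2\fh\big),\\
\cN_3&=\tfrac12|\xi_t|^2-\sigma\big(H(\eta)-H(\bar\eta)-H'(\bar\eta)\xi\big)-\big(\beta(H)-\sigma H\big).
\end{align*}
We use the spaces
\begin{align*}
\cX&=\{(\zeta,\phi):\ \zeta\in\sqrt\ep\cS,\ \zeta_t\in\cS,\ \phi\in\cS\},\\
\cY&=\{(f_1,f_2,f_3)\text{ flat}:\ f_1\in\ep\cS^1,\ \p_tf_2\in\ep\cS^1,\ f_3\in\sqrt\ep\cS^1\},
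\end{align*}
and the small parameter $\vartheta=\delta/\sqrt\ep\in[\ep^{1/2},\ep^{1/10}]$. If $Z\in\delta\cX$, and $Z'\in\alpha\cX$ is flat with $\alpha\le\delta$, then
\begin{equation}\label{Nlip}
\cN(Z+Z')-\cN(Z)\in\vartheta\alpha\cY .
\end{equation}
Indeed, $\xi$ and $J-\bar J$ belong to $\sqrt\ep\delta\cS$, and $\ep^2\fh$ belongs to $\ep\delta\cS$. The time derivatives of all three belong to $\delta\cS$. Their increments satisfy the same bounds with $\alpha$ in place of $\delta$. The term $J-\bar J-\Div\zeta$ is at least quadratic in $\nabla\xi$, and the increment of $\ep^2\p_t(\fh+\phi_t)$ lies in $(\ep^2+\ep\delta)\alpha\cS$. So the increments of $\cN_1$ and $\p_t\cN_2$ lie in $\sqrt\ep\delta\alpha\cS=\vartheta\alpha\ep\cS$. The increment of $\cN_3$ lies in $\delta\alpha\cS=\vartheta\alpha\sqrt\ep\cS$.

\subsubsection*{Step 2: An approximate inverse}
For each $f\in\cY$ we construct a flat $\mathcal Rf\in\cX$ with
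\begin{equation}\label{Rinv}
\cL\mathcal Rf-f\in\sqrt\ep\,\cY .
\end{equation}
Let $\zeta'=\nabla\Delta^{-1}f_2$, where $\Delta$ carries the Dirichlet condition. Then $\zeta'\in\ep\cS$ and $\zeta'_t\in\ep\cS^1$. Let $(z,q)$ be given by Lemma~\ref{lem.ac} for the source $\ep^{-1}(f_1-\bar M\zeta'_t-\bar G\zeta')$. Let $(\zeta^s,\phi^s)\in\sqrt\ep\cS$ be given by Lemma~\ref{lem.slow} for the source $-f_3$. Put
\[
\mathcal Rf=(\zeta'+\ep z+\zeta^s,\ q+\phi^s).
\]
This belongs to $\cX$, and
\[
\cL\mathcal Rf-f=\big(0,\ -\ep^2\bar J\phi^s_t,\ -\bar\cJ(\zeta'+\ep z)_N\big).
\]
The time derivative of the second entry lies in $\ep^{3/2}\cS^1$, and the third entry lies in $\ep\cS$. This proves \eqref{Rinv}.

\subsubsection*{Step 3: Matching the initial data}
Take the formal Taylor series of $\eta$ determined by the data. Define that of $\phi$ by $\phi(0)=\phi_0$ and $\fh=h(\eta)$. Choose $m_0$ so that $\cW_1(0)=0$. By \eqref{data}, $m_0$ and $\mu-\bar J$ are $O(\ep\delta)$. By compatibility and \eqref{FW}, the formal series satisfies $\cW=0$. The first two of these equations can be written as
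\[
\nabla\eta^T\xi_t=\nabla\phi+\nabla\bar\eta_t^T\xi+m_0,\qquad
\ep\phi_t=-\ep^{-1}\varrho^{-1}(\mu/J)+\ep\big(\bar p-\bar\eta_{tt}\cdot\xi+\tfrac12|\xi_t|^2\big).
\]
In the time variable $t/\ep$, these are evolution equations for $\xi/(\ep\delta)$ and $\phi/\delta$. Their right-hand sides are uniformly smooth because $\delta\ge\ep$, and their data are $O(1)$. Hence $(\ep\p_t)^j\zeta(0)=O(\ep\delta)$ and $(\ep\p_t)^j\phi(0)=O(\delta)$ for all $j$. On $\Gamma$ we have $\phi(0)=0$ and $\phi_t=-\bar\cJ\zeta_N+\cN_3$, so there $(\ep\p_t)^j\phi(0)=O(\ep\delta^2)$.

Borel's construction in the variable $t/\ep$ gives $Z_0=(\zeta,\phi)$ with this Taylor series, supported in $t\le\ep$, such that
\[
\zeta\in\ep\delta\cS,\qquad\phi\in\delta\cS,\qquad\phi|_\Gamma\in\ep\delta^2\cS .
\]
The residual $\cW(Z_0)$ is flat. Together with their $\ep\p_t$ derivatives, $\cW_1$ and $\p_t\cW_2$ are $O(\delta)$ for $t\le\ep$ and $O(\ep\delta)$ for $t\ge\ep$, while $\cW_3$ is $O(\delta^2)$. Therefore $\cW(Z_0)\in\delta\cY$.

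\subsubsection*{Step 4: The iteration}
Set $Z_{n+1}=Z_n-\mathcal R\cW(Z_n)$. By \eqref{Nlip} and \eqref{Rinv}, $Z_n\in\delta\cX$ and $\cW(Z_n)\in\vartheta^n\delta\cY$. Let $\eta_a$ correspond to $Z_n$ with $n$ large. By \eqref{FW}, $F(\eta_a)$ is flat and as small as required.

For admissibility take $U=\bar\eta_t$ and $W=\xi_t$. Condition (A1) follows from \eqref{threshold}, and $G_t$ is bounded because $\nabla F_1(\eta_a)$ is. Since $Z_n-Z_1\in\vartheta\delta\cX$ and $\vartheta\to0$, the constant $C_0$ can be chosen independently of $n$. This proves Proposition~\ref{prop.app}.\qed

\subsection{The proof of Theorem \ref{thm1}}
Fix $s\ge10$, and let $K$ be given by Proposition~\ref{prop.NM}. Apply Proposition~\ref{prop.app} with $2K+1$ in place of $K$. For small $\ep$ the resulting pair is tempered to order $K$, and $\norm{F(\eta_a)}_{C^K}\le\ep^K$. We obtain a unique smooth solution on $[0,T]$, with $\norm{\eta-\eta_a}_{C^s}\le\ep^s$. Each $\eta(t,\cdot)$ is an embedding, because it is close to $\bar\eta(t,\cdot)$ in $C^1$. By uniqueness the solution does not depend on $s$. Since $s$ is arbitrary, \eqref{conv} follows.\qed

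\section{Parametric instability above the threshold}\label{sec.inst}

In this section $\sigma$ is fixed, constants may depend on it, and $\Omega$ is the unit ball. Let $\Delta_S$ and $\nabla_S$ be the angular Laplacian and gradient. On spherical harmonics of degree $n$, the operator $\sS=-\sigma(\Delta_S+2)$ is multiplication by $s_n=\sigma(n-1)(n+2)$. The capillary frequencies are $\omega_n=(ns_n)^{1/2}$.

We first treat the resonant Mach numbers
\begin{equation}\label{res}
\ep=\frac{\pi}{2\omega_\ell},\qquad\ell\to\infty,
\end{equation}
for which $\ell\approx k\approx\ep^{-2/3}$. We assume \eqref{standing} and $\delta k/|\log\ep|\to\infty$. Fix an integer $m\ge10$ and set
\[
b(t)=\delta\cos(\pi t/\ep),\qquad\lambda=\frac{\ell\delta}2,\qquad T=\frac{2m|\log\ep|}\lambda,\qquad\alpha=k^{-5/2-1/m}.
\]
Note that $T\to0$ and $\lambda\lesssim|\log\ep|^2$. The norm of $H^s(\Omega(t))$ is the quotient norm from $H^s(\mathbb R^3)$.

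\begin{prop}\label{prop.inst}
For large $\ell$ there is a smooth solution of \eqref{euler} on $[0,T]$ with $\norm{u(t_*)}_{H^{5/2+2/m}(\Omega(t_*))}\ge m$ at some time $t_*\le T$. There is a function $\phi_0$ vanishing on $\Gamma$ such that, for $j\le m$,
\[
\ep\norm{\phi_0}_{C^j}+\norm{\eta_0-y}_{C^j}+\norm{v_0-\nabla\phi_0}_{C^j}+\norm{\rho_0-1}_{C^j}\le C_j\ep\delta .
\]
The constants $C_j$ do not depend on $m$.
\end{prop}

We construct an approximate potential flow $u=\nabla_x\Phi$, in coordinates $y=x/R(t)$ in which the liquid occupies $r=|y|<1+\psi(t,y/|y|)$. Put
\[
D=\p_t-\frac{R'}R\,y\cdot\nabla,\qquad\fh=-D\Phi-\frac{|\nabla\Phi|^2}{2R^2}.
\]
The momentum equation then holds with $h=\fh$. The other equations are $\cE_0=0$ in the liquid and $\cE_1=\cE_2=0$ at $r=1+\psi$, where
\begin{align*}
\cE_0&=-\Delta\Phi-\ep^2R^2\,\frac{\varrho'}{\varrho}(\ep^2\fh)\,\big(D\fh+R^{-2}\nabla\Phi\cdot\nabla\fh\big),\\
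\cE_1&=\psi_t+\frac{R'}R(1+\psi)-\frac{\p_r\Phi}{R^2}+\frac{\nabla_S\psi\cdot\nabla_S\Phi}{R^2(1+\psi)^2},\qquad
\cE_2=\beta(H)-\fh .
\end{align*}

The construction starts on the interval $[-1,T]$. Whenever we solve an inhomogeneous linear equation, we cut off the source near the left endpoint on the time scale $\ep$, and take zero initial data. Each such step shortens the interval by $\ep$. After a fixed number of steps the interval still contains $[0,T]$. For solutions of $\ep^2\chi_{tt}-\Delta\chi=f$ with $\chi|_\Gamma=0$ and zero data, we use the standard estimates
\begin{equation}\label{wave}
\norm{\chi(t)}_1\lesssim\ep^{-1}\int^t\norm f_0,\qquad\norm\chi_{i+2}\lesssim\norm f_i+\norm{(\ep\p_t)^2\chi}_i .
\end{equation}
They also apply to $(\ep\p_t)^j\chi$. We call a quantity \emph{negligible} if, for any prescribed $K$, its $C^K$ norm is at most $\ep^K$ for small $\ep$ once the construction has been carried far enough.

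We prove Proposition~\ref{prop.inst} in five steps.

\subsection*{Step 1: The breathing drop}
Take $\psi=0$, $R=1+\ep z(t)$ and $\Phi^0=\chi(t,r)+c(t)$, with $\chi=0$ at $r=1$. Choose $c'$ so that $\cE_2=0$. The enthalpy is then
\[
\fh^0=\beta(2/R)-\chi_t+Q-Q|_{r=1},\qquad Q=\frac{R'}Rr\p_r\chi-\frac{|\nabla\chi|^2}{2R^2}.
\]
Let $\langle\cdot\rangle$ be the mean over $\Omega$. In place of $\cE_1=0$ we impose conservation of mass, $R^3\langle\varrho(\ep^2\fh^0)\rangle=\varrho(\ep^2\beta(2))$. The equations take the form
\[
\ep^2\chi_{tt}-\Delta\chi=\ep N_1(\chi,z),\qquad z=\tfrac13\langle\ep\chi_t\rangle+N_2(\chi,z).
\]
The $N_i$ are uniformly smooth expressions in $\chi$, $z$ and their $(\ep\p_t,\nabla)$ derivatives. Each term is at least quadratic, or is linear with a factor $\ep$. On $\delta\cS$ they therefore send increments in $\alpha'\cS$ to increments in $\delta\alpha'\cS$.

The linear part is solved by
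\[
\chi_0=-\frac{\sin\pi r}{\pi r}\,b(t),\qquad z_0=\tfrac13\langle\ep\p_t\chi_0\rangle ,
\]
and $\p_r\chi_0=b$ at $r=1$. By \eqref{wave}, each successive correction gains a factor $\delta$. We obtain $(\chi,z)\in(\chi_0,z_0)+\delta^2\cS$ with negligible residuals. Differentiating the mass relation in time shows that $\cE_1$ is negligible too. We record that $R-1\in\ep\delta\cS$ and
\begin{equation}\label{radial}
-\p_r\fh^0|_{r=1}-b'\in\frac{\delta^2}\ep\cS,\qquad U^0:=R^{-2}\nabla\chi-\frac{R'}Ry\in\delta\cS ,
\end{equation}
and that $U^0|_{r=1}=-\cE_1y$ is negligible.

\subsection*{Step 2: The Mathieu system}

\begin{lem}\label{lem.mathieu}
For $n\ge0$ consider the system
\[
q'=n\Theta,\qquad\Theta'=-(s_n+b')q,
\]
with the norm $(1+n)^{1/4}|q|+(1+n)^{-1/4}|\Theta|$. For $-1\le t'\le t\le1$, its propagator has norm $\lesssim e^{\lambda(t-t')}$, uniformly in $n$. For $n=\ell$ there is a real solution with norm $\approx e^{\lambda(t-T)}$ on $[-1,T]$, such that $\ell^{-1/4}|\Theta(t_*)|\approx1$ for some $t_*\in[T-4\ep,T]$.
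\end{lem}

\begin{proof}
For $n\le2\ell$ set $\tilde\Theta=\Theta+bq$, which changes the norm by a bounded factor. Then
\[
q'=n(\tilde\Theta-bq),\qquad\tilde\Theta'=-s_nq+nb(\tilde\Theta-bq).
\]
For $n\le1$ these coefficients are bounded, and we are done. For $2\le n\le2\ell$, the function $Z=e^{i\omega_nt}(\sqrt{s_n}\,q+i\sqrt n\,\tilde\Theta)$ satisfies
\[
Z'=-\frac{n\delta}2\big(e^{2i(\omega_n-\omega_\ell)t}+e^{2i(\omega_n+\omega_\ell)t}\big)\overline Z+O(\delta^2k^{1/2})|Z| .
\]
Here $|\omega_n-\omega_\ell|\gtrsim k^{1/2}$ unless $n=\ell$. For $n>2\ell$, define $Z$ with $\Theta$ in place of $\tilde\Theta$. Then
\[
Z'=-\frac i2\Big(\frac n{s_n}\Big)^{1/2}b'\,\big(Z+e^{2i\omega_nt}\overline Z\big).
\]
These coefficients have size $\lesssim\lambda$ and oscillate at frequencies $\gtrsim1/\ep$.

For every $n\ge2$ we thus have a real-linear system $Z'=(A_0+A_1'+A_2)Z$ with
\[
|A_1'|\lesssim\lambda,\qquad|A_1|\lesssim\lambda k^{-1/2},\qquad|A_2|\lesssim\lambda^2k^{-1/2}.
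\]
Here $A_0Z=-\lambda\overline Z$ if $n=\ell$, and $A_0=0$ otherwise. The function $\tilde Z=(1-A_1)Z$ solves $\tilde Z'=(A_0+O(\lambda^2k^{-1/2}))\tilde Z$. Since $\lambda^2k^{-1/2}\to0$, the bound for the propagator follows.

For $n=\ell$, take $\tilde Z(-1)=i\ell^{3/4}e^{-\lambda(1+T)}$. Duhamel's formula gives $Z=i\ell^{3/4}e^{\lambda(t-T)}(1+o(1))$. Choose $t_*$ with $\cos\omega_\ell t_*=1$.
\end{proof}

\subsection*{Step 3: Sound coupled to ripples}
For a space $B$ of functions on $\Omega$ or $\Gamma$, write $f\in\cT(B)$ if
\[
\norm{(\ep\p_t)^j(k^{-1}\nabla)^if(t)}_B\le C_{ij}e^{\lambda(t-T)}\quad\text{for all }i,j .
\]
On $\Gamma$ the derivatives are taken along the rotation fields. Interpolation gives $\cT(H^s)\subset k^{s'-s}\cT(H^{s'})$ for $s'\ge s$. Define
\begin{align*}
\cX_k&=\cT(H^1(\Omega))\times k^{-3/4}\cT(H^{1/4}(\Gamma)),\\
\cY_k&=\ep\cT(L^2(\Omega))\times k^{-3/4}\cT(H^{1/4}(\Gamma))\times k^{-3/4}\cT(H^{-1/4}(\Gamma)),\\
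\cM(\phi,\psi)&=\big(\ep^2\phi_{tt}-\Delta\phi,\ \ \psi_t-\p_r\phi,\ \ \phi_t+(\sS+b')\psi\big).
\end{align*}

\begin{lem}\label{lem.model}
For each $f\in\cY_k$ there is $Z\in\cX_k$ with $\cM Z-f\in\ep^{1/10}\cY_k$. There is also $Z_1=(\phi_1,\psi_1)\in\cX_k$, of angular degree $\ell$, such that $\cM Z_1\in\ep^{1/10}\cY_k$ and
\begin{equation}\label{lower}
\norm{r\p_r\phi_1(t_*)}_{L^2(r<1-1/k)}\gtrsim1 .
\end{equation}
\end{lem}

\begin{proof}
Let $\cH$ be harmonic extension from $\Gamma$. Its adjoint $\cH^*$ maps $H^s(\Omega)$ to $H^{s+1/2}(\Gamma)$ for $s\ge0$. Let $\mathsf D$ be the Dirichlet-to-Neumann map, which is multiplication by $n$ in degree $n$. Green's formula reads $\p_r\phi=\mathsf D(\phi|_\Gamma)+\cH^*\Delta\phi$.

Given $f=(f_0,f_1,f_2)$, solve in turn
\begin{gather}
q_t=\mathsf D\Theta+f_1-\cH^*f_0,\qquad\Theta_t+(\sS+b')q=f_2,\label{ode}\\
\ep^2\phi^D_{tt}-\Delta\phi^D=\tilde f:=f_0-\ep^2\cH\Theta_{tt},\qquad\phi^D|_\Gamma=0.\label{dir}
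\end{gather}
Set $\phi=\cH\Theta+\phi^D$ and $\psi=q+\ep^2\cH^*\phi_t$. By Green's formula,
\begin{equation}\label{err}
\cM(\phi,\psi)-f=\big(0,\ 0,\ (\sS+b')\ep^2\cH^*\phi_t\big).
\end{equation}

Lemma~\ref{lem.mathieu} and Duhamel's formula give $k^{3/4}(q,\Theta)\in\cT(H^{1/4}\times H^{-1/4})$. Here rotations commute with \eqref{ode}, and time derivatives are read from \eqref{ode} using $\ep k^{3/2}\approx1$. It follows that $\cH\Theta\in\cT(H^1)$ and $\tilde f\in\cT(L^2)$.

Since $k^{-3/4}\delta/\ep\lesssim1$, equation \eqref{ode} also gives $\Theta_t\in\cT(H^{-2})$. Therefore $(1-\Delta_S)^{-1}\tilde f\in\ep\cT(L^2)$. The operator $\Delta_S$ commutes with \eqref{dir}, so \eqref{wave} gives $(1-\Delta_S)^{-1}\phi^D\in\cT(H^2)$. As $\Delta_S$ is a second-order operator with smooth coefficients on $\overline\Omega$, we get $\phi^D\in\cT(L^2)$. The second estimate in \eqref{wave} now gives $\phi^D\in\cT(H^2)$.

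Hence $\phi\in\cT(H^1)$ and $\ep^2\cH^*\phi_t\in\ep\cT(H^{3/2})$, so $(\phi,\psi)\in\cX_k$. The error \eqref{err} lies in $(\ep k+\delta k^{3/4})\cY_k\subset\ep^{1/10}\cY_k$.

For $Z_1$, take $f=0$. Let $(q,\Theta)$ be the growing solution of Lemma~\ref{lem.mathieu} times $k^{-3/4}Y_\ell$, where $Y_\ell$ is a real $L^2$-normalized spherical harmonic of degree $\ell$. Continue with \eqref{dir} as above. At time $t_*$ we have $\cH\Theta=c_\ell r^\ell Y_\ell$ with $|c_\ell|\approx k^{-1/2}$, and this function satisfies \eqref{lower}. Since $\phi^D$ has degree $\ell$ and is bounded in $H^2$, we have $\norm{\phi^D}_1\lesssim k^{-1}$. This proves \eqref{lower}.
\end{proof}

\subsection*{Step 4: The nonlinear terms}
Put $\Phi=\Phi^0+\phi$ and $Z=(\phi,\psi)$. In $\cE_1$ and $\cE_2$, replace each function evaluated at $r=1+\psi$ by its Taylor polynomial at $r=1$, of a large fixed degree. Write the resulting expression as $\cE(0)+\cM Z+\cN_k(Z)$. The term $\cE(0)$ is negligible by Step 1. We claim that, for $Z\in\alpha\cX_k$ and $Z'\in\alpha'\cX_k$ with $\alpha'\le\alpha$,
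\begin{equation}\label{Nk}
\cN_k(Z+Z')-\cN_k(Z)\in\vartheta\alpha'\cY_k,\qquad\vartheta:=\ep^{1/10}+k^{5/2}\alpha=\ep^{1/10}+k^{-1/m}.
\end{equation}
For $(\phi,\psi)\in\cX_k$, the trace and Gagliardo--Nirenberg inequalities give the following sizes in the classes $\cT$.
\[
\begin{array}{c|cccc}
&L^2(\Omega)&L^2(\Gamma)&L^8(\Gamma)&L^\infty\\\hline
\ep\phi_t,\ \nabla\phi&1&k^{1/2}&k^{5/4}&k^{3/2}\\
\psi&&k^{-3/4}&k^{-1/4}&1\\
\nabla_S\psi&&1&k^{3/4}&k
\end{array}
\]
Each further space derivative costs $k$, and each time derivative costs $k^{3/2}$.

\emph{The interior equation.} Let $\mathsf v=(\ep\Phi_t,\nabla\Phi,z,\ep z',\ep^2z'')$. Each term of $\cE_0-(\ep^2\Phi_{tt}-\Delta\Phi)$ is $\ep$ times a product of at least two entries of $(\mathsf v,\ep\p_t\mathsf v,\ep\nabla\mathsf v)$, with a coefficient that is uniformly smooth in $(y,\mathsf v)$. Since $\ep k\le1$, the increment lies in $\ep(\delta+k^{3/2}\alpha)\alpha'\cT(L^2)$.

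\emph{Linear boundary terms.} In $\cE_1$, the linear terms not contained in $\cM$ have the form $O(\delta)\psi$ and $O(\ep\delta)\p_r\phi$. In the norm of $\cY_k$ they gain the factors $\delta$ and $\ep\delta k^{3/2}\approx\delta$. In $\cE_2$ we use
\[
-\fh=-\fh^0+\phi_t+U^0\cdot\nabla\phi+\frac{|\nabla\phi|^2}{2R^2}.
\]
By \eqref{radial}, the linear terms not contained in $\cM$ are $O(\delta^2/\ep)\psi$, $O(\ep\delta)\sS\psi$, and $U^0|_{r=1}\cdot\nabla\phi$. They gain $\delta^2/\ep\le\ep^{1/5}$, $\delta$, and a negligible factor, respectively.

\emph{Quadratic boundary terms.} In $\cE_1$ these are $O(1)$ multiples of $\psi\p_r^2\phi$, $\nabla_S\psi\cdot\nabla\phi$ and $\delta\psi^2$. Their increments lie in
\[
k^{3/2}\alpha\alpha'\cT(L^2)\subset k^{5/2}\alpha\alpha'\cdot k^{-3/4}\cT(H^{1/4}).
\]
In $\cE_2$ they are $O(1)$ multiples of
\[
\psi\,\p_r\phi_t,\quad|\nabla\phi|^2,\quad\delta\psi\,(\nabla\phi,\nabla^2\phi),\quad\frac\delta\ep\psi^2,\quad(\psi,\nabla_S\psi)\cdot(\psi,\nabla_S\psi,\nabla_S^2\psi).
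\]
Estimate the first factor in $L^8$ and the second in $L^2$. Since $L^{8/5}(\Gamma)\subset H^{-1/4}(\Gamma)$, the increments lie in
\[
k^{7/4}\alpha\alpha'\cT(H^{-1/4})=k^{5/2}\alpha\alpha'\cdot k^{-3/4}\cT(H^{-1/4}).
\]
Terms of higher order contain further factors $\psi\p_r$, $\psi$, $\nabla_S\psi$ or $\ep^2\nabla_S^2\psi$. Each of these costs $\lesssim k\alpha\ll1$. This proves \eqref{Nk}.

The residual $\cM Z+\cN_k(Z)$ of $Z=\alpha Z_1$ lies in $\vartheta\alpha\cY_k$. By \eqref{Nk}, each correction made with Lemma~\ref{lem.model} gains a factor $\vartheta$. After finitely many steps we obtain
\begin{equation}\label{Zfinal}
Z\in\alpha Z_1+\vartheta\alpha\cX_k
\end{equation}
with negligible residual.

Extend $\Phi^0$ and $\phi$ across $r=1$ by Seeley's operator, which preserves the classes $\cS$ and $\cT$. Radial derivatives cost $k$, while $k|\psi|\lesssim k^{-3/2}$. By Taylor's theorem, the truncation errors in $\cE_1$ and $\cE_2$ are negligible when the degree is large. For the same reason $\cE_0$ is negligible throughout $r<1+\psi$.

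\subsection*{Step 5: The exact solution}
Add a negligible radial field to $\nabla_x\Phi$ so that the kinematic condition holds exactly, and call the result $u_a$. Let $\eta_a$ be the flow of $u_a$ that starts from
\[
\eta_a(0,y)=R(0)\big(1+\varpi(|y|)\psi(0,y/|y|)\big)y,
\]
where $\varpi$ is a fixed cutoff equal to $0$ near $0$ and to $1$ near $1$. Let $\mu$ correspond to the initial density $\varrho(\ep^2\fh)$.

By the table above, $|\nabla u_a|\lesssim\delta+k^{-1/m}$, and $|(\ep\p_t)^j\nabla^iu_a|\lesssim k^{i-1}$ for $i\ge1$. Thus $\nabla\eta_a$ is close to the identity, and $\norm{(\eta_a,\mu)}_{C^j}\lesssim\ep^{-j}$. Integrating the continuity equation along the flow shows that $h(\eta_a)-\fh$ is negligible there. Hence $F(\eta_a)$ is negligible.

We check admissibility with $1-2/\nu=1/m$, $U=0$ and $W=\p_t\eta_a$. The trace bounds of the table also hold on the surface $r=1+\psi$. Interpolating between $L^2$ and $L^\infty$ there gives
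\[
\norm{(\ep\p_t)^j\nabla^{i+1}\phi}_{L^\nu}\lesssim k^{i+1/2+1/m}\alpha=k^{i-2}.
\]
The case $i=2$ and the equation $\p_t\nabla\eta_a=(\nabla u_a\circ\eta_a)\nabla\eta_a$ give the trace bounds in (A2). The other bounds in (A2) are immediate, since $|\nabla_S^2\psi|\lesssim k^2\alpha$. The cases $i\le1$ give (A3), since $k^{-1}\le\delta$. Condition (A1) follows from the choice of $T$. The corrections in Step 1 and in \eqref{Zfinal} are small compared with the leading terms, so $C_0$ depends on $m$ but not on the number of corrections.

By Lemma~\ref{lem.compat}, a negligible change of $(\eta_a,\mu)$ makes $F(\eta_a)$ flat. Proposition~\ref{prop.NM} then gives a smooth solution $\eta$ on $[0,T]$, within $\ep^{m+1}$ of $\eta_a$ in $C^{m+1}$. It is an embedding, because $\Omega$ is convex and $\nabla\eta$ is close to the identity.

At $t=0$ the weight $e^{\lambda(t-T)}$ equals $\ep^{2m}$. So the data differ from those of the breathing drop by at most $\ep^3$ in $C^m$. The bounds for the data follow with $\phi_0=\chi(0)/R(0)$. Their constants come from $(\chi_0,z_0)$ and are independent of $m$.

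At time $t_*$ the liquid contains the ball $\mathcal B=\{|x|<R(t_*)(1-1/k)\}$. On $\mathcal B$ we have $|u-\nabla_x\Phi|\lesssim\ep^m\ll\alpha$. Let $\Pi_\ell$ be the projection onto angular degree $\ell$. Since $\Phi^0$ is radial, \eqref{lower} and \eqref{Zfinal} give $\norm{\Pi_\ell(x\cdot u)}_{L^2(\mathcal B)}\gtrsim\alpha$. On the other hand,
\[
\norm{\Pi_\ell f}_{L^2(\mathcal B)}\lesssim\ell^{-s}\norm f_{H^s(\mathcal B)}.
\]
For even $s$ this follows by applying powers of $\Delta_S$, and for other $s\ge0$ by interpolation. Hence $\norm{u(t_*)}_{H^s}\gtrsim k^{s-5/2-1/m}$. For $s=5/2+2/m$ the right-hand side tends to infinity. This proves Proposition~\ref{prop.inst}.\qed

\subsection*{The proof of Theorem \ref{thm2}}
Data of a smaller amplitude also have amplitude $\delta$. We may therefore assume that $\delta\le\ep^{2/3}|\log\ep|^{3/2}$. Given $\ep$, let $\ep'$ be the nearest value of the form \eqref{res}, and put $r_\ep=(\ep/\ep')^2$. Then $r_\ep\to1$. The scaling
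\[
x=r_\ep x',\qquad t=r_\ep^{3/2}t',\qquad u=r_\ep^{-1/2}u',\qquad h=r_\ep^{-1}h'
\]
takes solutions with parameters $(\ep',\sigma)$ to solutions with parameters $(\ep,\sigma)$. Apply it to the solutions of Proposition~\ref{prop.inst}. Let $m=m(\ep)$ tend to infinity so slowly that the proposition applies and $T\to0$. Since the $C_j$ are independent of $m$, the data have amplitude $\delta$ and satisfy (1). They are compatible because the solutions are smooth. With $t_\ep=r_\ep^{3/2}t_*$, statements (2) and (3) follow.\qed

\appendix

\section{Constructing compatible initial data}\label{app}

Given smooth data, let $c_j=\p_t^jF_2|_{t=0}$, computed from the formal solution of $F_1=0$. In Eulerian variables this solution satisfies $D_tu=-\nabla h$ and $D_th=-\mathsf c^2\Div u$, where $D_t$ is the material derivative and $\mathsf c^2=\ep^{-2}(\varrho/\varrho')(\ep^2h)$.

By induction, $D_t^jh$ is a sum of terms that contain $j$ space derivatives in total. The only term in which they all fall on one factor is $\mathsf c^j\Delta^{j/2}h$ for even $j$, and $-\mathsf c^{j+1}\Delta^{(j-1)/2}\Div u$ for odd $j$. The expression $\p_t^j\beta(H)$ involves only the initial surface and tangential derivatives of $D_t^iu$ with $i<j$. Consequently
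\begin{equation}\label{triang}
c_j=\begin{cases}\mathsf c^j\,\p_n^jh_0+\cdots,&j\text{ even},\\ -\mathsf c^{j+1}\,n\cdot\p_n^ju_0+\cdots,&j\text{ odd}.\end{cases}
\end{equation}
The omitted terms depend only on the initial surface, on the normal derivatives of $(u_0,h_0)$ of order less than $j$, and on their tangential derivatives. The equations $c_j=0$ can thus be solved one after another.

\begin{lem}\label{lem.compat}
For each $K$ there is $K'$ such that the following holds for small $\ep$. Suppose that $(\eta_a,\mu)$ is admissible and tempered to order $K'$, and that $\norm{F(\eta_a)}_{C^{K'}}\le\ep^{K'}$. Then $(\eta_a,\mu)$ can be changed by at most $\ep^K$ in $C^K$ so that $F(\eta_a)$ becomes flat.
\end{lem}

\begin{proof}
Below, $m$ denotes numbers that depend on $K$ but not on $K'$. We call a quantity small if its $C^{K'-m}$ norm is at most $\ep^{-m}$ times a fixed power of $\ep^{-K'}$, and its norm in any $C^i$ with $i$ depending only on $K$ is at most $\ep^{K'-m}$. Only the second bound will be used.

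Computing a fixed number of Taylor coefficients from $F_1=0$ costs a fixed number of derivatives and of powers of $1/\ep$. Hence, up to order $2K+4$, the time derivatives of $\eta_a$ at $t=0$ differ from those of the formal solution by small quantities. In particular $c_j$ is small for $j\le2K+4$.

Keep $\eta_a(0)$ fixed, and use \eqref{triang} to change the normal derivatives of $(u_0,h_0)$ so that all $c_j$ vanish. The changes of order at most $2K+4$ are small. By Borel's lemma, the remaining changes can be realized by smooth functions of arbitrarily small $C^{2K+4}$ norm. We obtain compatible data within $\ep^{K'-m}$ of the old data in $C^{2K+4}$.

Up to order $K$, the Taylor coefficients of the new formal solution are within $\ep^{K'-m}$ of those of $\eta_a$ in $C^K$. Apply Borel's lemma again, now in $t$, to give $\eta_a$ exactly this formal series. Taking $K'$ large completes the proof.
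\end{proof}

\begin{rem}\label{rem.data}
The same construction produces data of any amplitude $\delta\in[\ep,1]$. On the initial domain of a reference flow, let $u_0=\bar u_0+\delta\nabla\hat\phi$ and $h_0=\bar p(0)+(\delta/\ep)\hat q$, with $\hat\phi=0$ on the boundary. The rescaled evolution equations in Step 3 of Section~\ref{sec.conv} show that $\ep^{j+1}c_j/\delta$ is a uniformly smooth expression in $(\hat\phi,\hat q)$. By \eqref{triang}, compatibility determines the even normal derivatives of $\hat\phi$ and $\hat q$ on the boundary, with uniform bounds. The odd normal derivatives, and the values outside a collar of the boundary, are free. In particular $-\p_nh_0$ can have size $\delta/\ep$ and either sign.
\end{rem}

\end{document}
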